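\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theom}{Theorem}[section]
\newtheorem{lema}[theom]{Lemma}
\newtheorem{propo}[theom]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theom]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\hr}{\widehat{\rho}}
\DeclareMathOperator{\sgn}{sgn}

\title[Hydrodynamics of the trapped Lieb--Liniger gas]{A Quantum Lax Operator and Generalized Hydrodynamics for the Lieb--Liniger Gas in a Trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
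We derive the Doyon--Yoshimura equation, generalized hydrodynamics with a force term, from the Schr\"odinger equation of the repulsive Lieb--Liniger gas in a slowly varying external potential. The result holds at every coupling and every macroscopic time, and it assumes no local equilibrium. Since the potential breaks integrability, no formula for the propagator is available. First, following the description of the quantum Benjamin--Ono spectrum by Nazarov--Sklyanin and Moll, we construct a self-adjoint quantum Lax operator whose compressed resolvent generates the Lieb--Liniger charges. Its commutator with the potential is exactly the force. Next, we show that this operator produces a classical random density on phase space as the number of particles grows. Finally, we express the variables conjugate to the rapidities through its resolvent, and close the equations of motion.
\end{abstract}

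\maketitle

\section{Introduction and statement of result}

An integrable gas is expected to obey, on long scales, a kinetic equation known as \emph{generalized hydrodynamics} \cite{BCDF,CDY}. Experiments take place in traps, which destroy the conservation laws behind this equation. Doyon--Yoshimura \cite{DY} predicted that a slowly varying trap merely adds a force term. Their equation is the standard model \cite{Cradle} of the quantum Newton's cradle \cite{KWW} and has been tested in cold Bose gases \cite{Malvania,Schemmer}. Its derivation postulates that the gas stays in local equilibrium.

In this paper we derive the equation from the many-body Schr\"odinger equation without that postulate. The result is Theorem~\ref{MAIN}.

\subsection{The Lieb--Liniger gas and its rapidities}
Fix $c>0$. The Lieb--Liniger Hamiltonian \cite{LL} for $N$ bosons on the line is
\[
H=-\sum_j\partial_{x_j}^2+2c\sum_{i<j}\delta(x_i-x_j),
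\]
defined by its quadratic form. We identify symmetric functions with elements of $\cH_N=L^2(\Omega_N)$, where $\Omega_N=\{x_1<\dots<x_N\}$. Put
\[
\theta(k)=2\arctan\frac kc,\qquad \varphi(k)=\theta'(k)=\frac{2c}{c^2+k^2},\qquad
S(x,k)=\sum_jk_jx_j+\frac12\sum_{i<j}\theta(k_j-k_i).
\]
For bounded, compactly supported $G$ on $\R^N$ let
\[
\psi_G(x)=(2\pi)^{-N/2}\int_{\R^N}G(k)e^{\ii S(x,k)}\,dk .
\]
We call $\psi_g$ a \emph{wave packet} if $g\in C_c^\infty(\R^N)$ is antisymmetric.

\begin{theom}[Gaudin \cite{Gaudin}, Heckman--Opdam \cite{HO}]\label{PLANCH}
The map $g\mapsto\psi_g|_{\Omega_N}$ extends to a unitary map from antisymmetric functions, normed in $L^2(\Omega_N)$, onto $\cH_N$. It carries multiplication by $\sum_jk_j^2$ to $H$.
\end{theom}

The $k_j$ are the \emph{rapidities}. We write $Q_f$ for the \emph{charge} that multiplies $g$ by $\sum_jf(k_j)$. Following Doyon--H\"ubner \cite{DH}, for bounded continuous $\zeta,f$ we define the \emph{rapidity density} on wave packets by
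\begin{equation}\label{RHOHAT}
\hr(\zeta\otimes f)\psi_g=\frac1N\sum_{i=1}^N\zeta(x_i/N)\,\psi_{f(k_i)g}.
\end{equation}

Throughout, $V\ge0$ is smooth and its derivatives of positive order are bounded. The trapped gas is governed by the form sum
\[
H_V=H+W,\qquad W=\sum_jV(x_j/N).
\]
Macroscopic position and time are $X=x/N$ and $T=t/N$.

\subsection{Generalized hydrodynamics with a force}
Let $\cP$ be the space of probability measures in $(X,k)\in\R^2$ with the weak topology. We write $\rho(F)=\int F\,d\rho$, and $*$ is convolution in $k$.

\begin{defin}
The set $\cA\subset\cP$ of \emph{admissible} states consists of the densities with $2\pi\rho\le1+\varphi*\rho$ almost everywhere.
\end{defin}

If $\rho\in\cA$ and $\rho(k^2)<\infty$, the \emph{effective velocity} $v_\rho$ is the solution $v$ of
\begin{equation}\label{VEFF}
v(X,k)+\int\varphi(k-k')\big(v(X,k)-v(X,k')\big)\rho(X,k')\,dk'=2k .
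\end{equation}
For almost every $X$ the integral term is a bounded nonnegative operator on $L^2(\rho(X,k)dk)$. Hence there is exactly one solution in this space, and its norm is at most that of $2k$.

\begin{defin}
A \emph{weak solution} is a weakly continuous curve $\rho_T\in\cA$, with $\rho_T(k^2)$ locally bounded in $T$, which satisfies in distributions
\begin{equation}\label{GHD}
\partial_T\rho+\partial_X(v_\rho\,\rho)-V'(X)\,\partial_k\rho=0 .
\end{equation}
\end{defin}

\subsection{Statement of result: Lax operator and hydrodynamic limit}
A bounded sequence $\psi_N\in\cH_N$ has \emph{limit law} $\PP$, a finite measure on $\cP$, if
\begin{equation}\label{LAW}
\big\langle\psi_N,\hr(F_1)\cdots\hr(F_n)\psi_N\big\rangle\longrightarrow\int\rho(F_1)\cdots\rho(F_n)\,d\PP(\rho)
\end{equation}
for all $n\ge0$ and all $F_l=\zeta_l\otimes f_l$ with $\zeta_l,f_l\in C_0(\R)$. The products make sense by Part~I below.

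\begin{theom}\label{MAIN}
Let $c>0$ and let $V$ be as above.
\begin{itemize}
\item {\rm[Part I: Quantum Lax operator]} There are a Hilbert space $\cK_N$, self-adjoint operators $\cL$ and $\sX$ on it, and a map $\iota\colon\cH_N\to\cK_N$ with $\iota^*\iota=N$, such that
\begin{equation}\label{COMPRESS}
Q_f=\iota^*f(\cL)\iota,\qquad \hr(\zeta\otimes f)=N^{-1}\iota^*\zeta(\sX)f(\cL)\iota .
\end{equation}
In particular $\|\hr(\zeta\otimes f)\|\le\|\zeta\|_\infty\|f\|_\infty$. For test functions in $C_0(\R)$, the commutator of any two operators \eqref{RHOHAT} tends to zero in norm as $N\to\infty$.

\item {\rm[Part II: Hydrodynamics in a trap]} Let $\psi_N$ be unit vectors with
\begin{equation}\label{HYP}
\sup_N\frac{\langle\psi_N,H_V\psi_N\rangle}N<\infty,\qquad
\lim_{M\to\infty}\limsup_{N\to\infty}\frac{\langle\psi_N,\#\{j:|x_j|>MN\}\psi_N\rangle}N=0 .
\end{equation}
Every subsequence has a further subsequence with a limit law. Suppose that $\psi_N$ has limit law $\PP_0$. Then $\PP_0$-almost every $\rho_0$ is the initial value of exactly one weak solution $(\rho_T)_{T\ge0}$ of \eqref{GHD}. For every $T\ge0$, the sequence
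\[
\psi_N(T)=e^{-\ii NTH_V}\psi_N
\]
has a limit law, which is the law of $\rho_T$. In particular, if $\PP_0$ is the point mass at $\rho_0$, then for all bounded continuous $\zeta,f$
\begin{equation}\label{LLN}
\big\|\big(\hr(\zeta\otimes f)-\rho_T(\zeta\otimes f)\big)\psi_N(T)\big\|\longrightarrow0 .
\end{equation}
\end{itemize}
\end{theom}

Here $N$ may run through any infinite set of integers. The theorem also holds for density matrices $\Gamma_N$: in the proof, replace $\psi_N$ by $\Gamma_N^{1/2}$ and use the Hilbert--Schmidt norm. Gaussian wells, double wells and periodic potentials are allowed. A harmonic trap is covered only after it is modified, outside an arbitrarily large fixed interval, so that its force is bounded. We obtain no rate of convergence.

\subsection{Interpretation of result: measurements and entropy}
Taking $f=1$ in \eqref{LLN} gives a law of large numbers for the positions of the bosons. Taking $\zeta=1$ gives one for their rapidities.

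The joint density also has a meaning independent of the formula \eqref{RHOHAT}. Multiply the wave function by the phase $\exp(\ii N\sum_jU(x_j/N))$ and then measure the rapidities. By Lemma~\ref{RULES}, their limiting distribution is that of $k+U'(X)$ under $\rho$. As $U$ varies these distributions determine $\rho$, by the limits taken in the proof of Proposition~\ref{COMMUTE}.

The following property of \eqref{GHD} is known formally \cite{Cradle}. We prove it for weak solutions in Section~\ref{SECentropy}.

\begin{propo}\label{ENTROPY}
Let $\rho_T$ be a weak solution with occupation function $n_T=2\pi\rho_T/(1+\varphi*\rho_T)$. For every Borel $s\colon[0,1]\to[0,\infty)$, the integral $\iint s(n_T)(1+\varphi*\rho_T)\,dX\,dk$ is independent of $T$.
\end{propo}

Thus the trapped quantum gas produces no Yang--Yang entropy in times of order $N$.

\subsection{Motivation}
Our method comes from Moll's paper \cite{Moll} on the quantum Benjamin--Ono equation, which builds on Nazarov--Sklyanin \cite{NS}. There one enlarges the state space and finds on it a self-adjoint first-order operator, the quantum Lax operator. A single matrix element of its resolvent encodes the exact quantum spectrum, and the same matrix element in the classical theory encodes the action variables. This permits an exact comparison of the two theories.

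We build such an operator for the Bose gas, where the actions are the rapidities, and use it to pass from the quantum gas to its classical limit. A charge $Q_f$ has no simple commutator with the trap. The operator $\cL$ does, because it is of first order: $\ii N[W,\cL]=-V'(\sX)$. We use the idea of \cite{Moll,NS} but none of their theorems.

\subsection{Outline}
Section~\ref{SECcomments} compares Theorem~\ref{MAIN} with earlier work. Section~\ref{SECclassical} rewrites \eqref{GHD} as a Vlasov equation and proves uniqueness. Section~\ref{SEClax} constructs $\cL$. Section~\ref{SECsymbols} completes Part~I and introduces classical symbols of operators. Section~\ref{SECfree} computes the symbols of the variables conjugate to the rapidities. Section~\ref{SECproof} proves Part~II.

\section{Comments and comparison with previous results}\label{SECcomments}

\subsection{Comparison with results for classical gases}
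Generalized hydrodynamics has been proved for hard rods by Boldrighini--Dobrushin--Sukhov \cite{BDS}, for the box-ball system by Croydon--Sasada \cite{CS}, and recently for the Toda lattice by Aggarwal--Nicoletti \cite{AN}. These dynamics are classical and integrable. Our concern is the case $V''\not\equiv0$, in which $H_V$ does not conserve the charges and no Bethe ansatz is known. We know of no earlier derivation of \eqref{GHD} for the trapped Lieb--Liniger gas.

\subsection{Comparison with results for quantum gases}
The closest work is that of Doyon--H\"ubner \cite{DH}. For $V=0$ they propose four routes from Bethe wave functions to hydrodynamics, and they point out the missing steps in each. We owe them the operator \eqref{RHOHAT}, the relation between positions and free coordinates that underlies Section~\ref{SECfree}, and the convexity used in Lemma~\ref{STAB}. The norm bounds of Part~I and the control of the force are what we add. Bulchandani--Essler \cite{BE} give an exact transport equation for a different quantum gas, the Calogero model.

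Formally, our $\cL$ quantizes the Zakharov--Shabat problem written as a linear system for the powers of its Riccati variable. The usual $2\times2$ quantization is due to Sklyanin \cite{Sklyanin}. We have not met the self-adjoint version below in the literature.

\subsection{Comments on the limit equation}
For $V=0$, the change of coordinates that turns \eqref{GHD} into free transport is due to Doyon--Spohn--Yoshimura \cite{DSY}. H\"ubner--Doyon \cite{HD} proved existence and uniqueness in that case, under a bound on the occupation function. With a force the same coordinates give a nonlinear equation, which we treat by Dobrushin's argument \cite{Dobrushin}.

\section{Classical hydrodynamics: free coordinates and uniqueness}\label{SECclassical}

In this section we show that \eqref{GHD} is equivalent to a Vlasov equation with a Lipschitz field.

\subsection{Free coordinates}
Let $\cP_c\subset\cP$ consist of the measures whose $X$-marginal has no atoms. For $\rho\in\cP_c$ put
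\[
Y_\rho(X,k)=X+\frac12\int\sgn(X-X')\varphi(k-k')\,d\rho(X',k'),
\]
and let $\Phi\rho$ be the image of $\rho$ under $(X,k)\mapsto(y,k)=(Y_\rho(X,k),k)$. We have $|Y_\rho-X|\le1/c$. The function $Y_\rho(X,k)$ is jointly continuous in $(\rho,X,k)$, so $\Phi$ is continuous on $\cP_c$. Moreover $Y_\rho-X$ is nondecreasing in $X$, and $|\partial_kY_\rho|\le\|\varphi'\|_\infty$. So $Y_\rho(\cdot,k)$ has an inverse $X_\rho(y,k)$, which is Lipschitz in $(y,k)$ uniformly in $\rho$.

\begin{lema}\label{STAB}
For $a=1,2$ let $(X^a,k^a)$ be random variables on one probability space, with laws $\rho^a\in\cP_c$, and put $y^a=Y_{\rho^a}(X^a,k^a)$. Then
\[
\|X^1-X^2\|_2\le\|y^1-y^2\|_2+\|\varphi'\|_\infty\|k^1-k^2\|_2 .
\]
In particular $\Phi$ is injective.
\end{lema}

\begin{proof}
We may assume the right side is finite, so that $d=X^1-X^2\in L^2$. Let primes denote an independent copy, and put $s^a=\sgn(X^a-X^{a\prime})$ and $\varphi^a=\varphi(k^a-k^{a\prime})$. Then
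\[
y^1-y^2=d+\tfrac12\mathbb E'\big[(s^1-s^2)\varphi^1\big]+\tfrac12\mathbb E'\big[s^2(\varphi^1-\varphi^2)\big].
\]
Multiply by $d$ and take expectations. By symmetry the middle term gives $\frac14\mathbb E[(s^1-s^2)(d-d')\varphi^1]$, which is nonnegative because $\sgn$ is nondecreasing. The last term has $L^2$ norm at most $\|\varphi'\|_\infty\|k^1-k^2\|_2$. This proves the estimate. If $\Phi\rho^1=\Phi\rho^2$, apply it to $X^a=X_{\rho^a}(y,k)$, with $(y,k)$ distributed by this common measure.
\end{proof}

\subsection{The Vlasov equation}
Define
\begin{gather*}
\beta_\rho(X,k)=-\frac12\int\sgn(X-X')\big(V'(X)-V'(X')\big)\varphi'(k-k')\,d\rho(X',k'),\\
b_\rho(y,k)=\big(2k+\beta_\rho(X,k),\,-V'(X)\big)\big|_{X=X_\rho(y,k)} .
\end{gather*}
The integrand of $\beta_\rho$ is bounded and Lipschitz in all four variables, since $V'(X)-V'(X')$ vanishes where the sign jumps. Hence $b_\rho$ is Lipschitz uniformly in $\rho$.

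\begin{defin}
A \emph{Vlasov solution} on $[0,T_0]$ is a measurable family $\rho_T\in\cP_c$, defined for $T$ in a set $E\ni0$ of full measure, with $\rho_0(k^2)+\int_0^{T_0}\rho_T(k^2)\,dT<\infty$, such that $\nu_T=\Phi\rho_T$ satisfies
\begin{equation}\label{VLASOV}
\nu_T(\xi)=\nu_0(\xi)+\int_0^T\nu_s(b_{\rho_s}\cdot\nabla\xi)\,ds\qquad(T\in E,\ \xi\in C_c^\infty(\R^2)).
\end{equation}
\end{defin}

\begin{propo}\label{UNIQUE}
Two Vlasov solutions with the same $\rho_0$ agree wherever both are defined. Moreover $\rho_T$ is the law of a pair $(X_T,k_T)$ on $(\R^2,\nu_0)$, where $\dot k_T=-V'(X_T)$ and $T\mapsto X_T-X_0$ is Lipschitz into $L^2(\nu_0)$.
\end{propo}

\begin{proof}
Given the solution, \eqref{VLASOV} is a linear continuity equation with a uniformly Lipschitz field. So $\nu_T$ is the image of $\nu_0$ under the flow $Z_T=(y_T,k_T)$ of $b_{\rho_T}$ \cite[Section~8.1]{AGS}. Put $X_T=X_{\rho_T}(Z_T)$.

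For two solutions, $Z^1_T-Z^2_T$ is bounded. By the Lipschitz property of the integrand of $\beta$ and by Lemma~\ref{STAB},
\[
\|\dot Z^1_T-\dot Z^2_T\|_2\le C\big(\|X^1_T-X^2_T\|_2+\|k^1_T-k^2_T\|_2\big)\le C'\|Z^1_T-Z^2_T\|_2 .
\]
Gronwall's lemma gives uniqueness. Finally $\|\dot Z_T\|_2$ is bounded on $[0,T_0]$, and Lemma~\ref{STAB} applied at two times gives the last claim.
\end{proof}

\subsection{Admissible states}

\begin{lema}\label{ADM}
\begin{itemize}
\item[\rm(i)] $\cA$ is closed in $\cP$.
\item[\rm(ii)] If $\rho\in\cP_c$ and $\Phi\rho\le(2\pi)^{-1}dy\,dk$, then $\rho\in\cA$.
\item[\rm(iii)] For $\rho\in\cA$ put $\bar\rho=\int\rho\,dk$, $e=\int k^2\rho\,dk$ and $\rho^\sharp=\operatorname{ess\,sup}_k\rho$. Then $\rho^\sharp\le C(1+\bar\rho^{1/2})$ and $\bar\rho^{\,2}\le\bar\rho+Ce$ for almost every $X$.
\end{itemize}
\end{lema}

\begin{proof}
Suppose that $\rho\in\cP$ satisfies $2\pi\rho\le dX\,dk+\varphi*\rho$ as measures. If $Z\subset\R$ is a null set, then $\mu=\rho(Z\times\cdot)$ satisfies $2\pi\mu\le\varphi*\mu$. Both sides have the same mass, so they are equal. Thus $(1-e^{-c|s|})\widehat\mu(s)=0$, and $\mu=0$. So the $X$-marginal is absolutely continuous. Hence so are $\varphi*\rho$ and $\rho$, and $\rho\in\cA$.

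The inequality of measures passes to weak limits, which proves (i). Under the hypothesis of (ii),
\[
2\pi\rho([X_1,X_2]\times B)\le\int_B\big(Y_\rho(X_2,k)-Y_\rho(X_1,k)\big)dk,
\]
which is the same inequality on rectangles.

For (iii), $\varphi/2\pi$ is the Cauchy density of width $c$. Iterating the admissibility condition $n$ times gives $\rho^\sharp\le n/2\pi+\bar\rho/(\pi nc)$, and we optimize in $n$. Next, $\bar\rho\le2R\rho^\sharp+e/R^2$ for all $R>0$. The choice $R=\bar\rho/4\rho^\sharp$ gives $\bar\rho^{\,3}\le32(\rho^\sharp)^2e\le C(1+\bar\rho)e$, which implies the second bound.
\end{proof}

\subsection{Equivalence of the two equations}

\begin{lema}\label{CHAIN}
Let $\rho_T\in\cA$ be weakly continuous on $[0,T_0]$. Let $v$ satisfy $\int_0^{T_0}\rho_T(k^2+v^2)\,dT<\infty$ and $\partial_T\rho+\partial_X(v\rho)-V'\partial_k\rho=0$. Let $\omega=v(1+\varphi*\rho)-\varphi*(v\rho)$ be the left side of \eqref{VEFF}. Then $\omega\rho$ is integrable in $(T,X,k)$, and for $\xi\in C^\infty_c(\R^2)$
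\begin{equation}\label{CHAINEQ}
\frac d{dT}\int\xi(Y_\rho,k)\,d\rho=\int\big[(\omega+\beta_\rho)\,(\partial_y\xi)(Y_\rho,k)-V'(X)\,(\partial_k\xi)(Y_\rho,k)\big]d\rho .
\end{equation}
\end{lema}

\begin{proof}
Put $J=v\rho$. In the variables $(T,X)$, Lemma~\ref{ADM}(iii) gives $\bar\rho\in L^1\cap L^2$ and $\varphi*\rho\in L^4_{\rm loc}(C_0(\R_k))$. Also $\int|J|\,dk\le\bar\rho^{1/2}(\int v^2\rho\,dk)^{1/2}$. So $J\in L^{4/3}(L^1(\R_k))$, and $|J|(1+\varphi*\rho)$ is integrable. Hence $\omega\rho$ is integrable.

The function $Y=Y_{\rho_T}(X,k)$ is continuous, and in distributions
\[
\partial_XY=1+\varphi*\rho,\qquad \partial_TY=-\varphi*J+\beta_\rho+V'\partial_kY .
\]
Here $\beta_\rho$ and $\partial_kY$ are bounded and continuous. Let $Y^\epsilon$ be a mollification of $Y$ in $(T,X)$, and test the equation for $\rho$ with $a(T)\xi(Y^\epsilon,k)$, where $a\in C_c^\infty(0,T_0)$. These test functions are smooth and supported in a fixed compact set $B$ in $(T,X)$.

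The continuous coefficients converge uniformly on the supports. The two remaining errors are bounded by constant multiples of
\[
\int_{B\times\R}|(\varphi*\rho)^\epsilon-\varphi*\rho|\,|J|\qquad\text{and}\qquad\int_{B\times\R}(\varphi*\rho)\,|J^\epsilon-J| .
\]
Both tend to zero by H\"older's inequality with exponents $4$ and $4/3$.
\end{proof}

\begin{propo}\label{EQUIV}
Every weak solution is a Vlasov solution. Every Vlasov solution with values in $\cA$ extends to a weak solution on $[0,T_0]$. In particular, a weak solution is determined by its initial value.
\end{propo}

\begin{proof}
For a weak solution $\omega=2k$, and \eqref{CHAINEQ} is \eqref{VLASOV}.

Conversely, take a Vlasov solution in $\cA$. By Proposition~\ref{UNIQUE} and Lemma~\ref{ADM}(i), it extends to a continuous curve in $\cA$ with $\rho_T(k^2)$ bounded. The Lipschitz curve $X_T-X_0$ has a bounded derivative in $L^2(\nu_0)$ for almost every $T$. So Lemma~\ref{CHAIN} applies with $v=\mathbb E[\dot X_T\mid X_T,k_T]$.

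Subtract \eqref{VLASOV} from \eqref{CHAINEQ}. We find that the image of $(\omega-2k)\rho\,dT$ in the variables $(T,y,k)$ has zero $y$-derivative. It is a finite measure, so it vanishes. The change of variables is injective, so $\omega=2k$ almost everywhere for $\rho\,dT$. Thus $v\rho=v_\rho\rho$. The last claim follows from Proposition~\ref{UNIQUE}.
\end{proof}

\subsection{Conservation of entropy}\label{SECentropy}
We prove Proposition~\ref{ENTROPY}. The function $\beta_\rho$ is $C^1$, with $\partial_X\beta_\rho=-V''\partial_kY_\rho$. Differentiating $X_\rho(Y_\rho(X,k),k)=X$ in $k$ gives $\partial_kX_\rho=-\partial_yX_\rho\,\partial_kY_\rho$ wherever $X_\rho$ is differentiable. Hence
\[
\operatorname{div}b_\rho=\partial_X\beta_\rho\,\partial_yX_\rho-V''\partial_kX_\rho=0
\]
almost everywhere, and the flow $Z_T$ preserves area. Since $dy=(1+\varphi*\rho)\,dX$, the integral in question equals $\iint s(2\pi\nu_T)\,dy\,dk$. It is therefore constant. \qed

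\section{Quantum Lieb--Liniger: Lax operator and Baker--Akhiezer function}\label{SEClax}

In this section we construct $\cL$ and prove \eqref{COMPRESS}. A state in the enlarged space describes the gas together with one marked cluster of coinciding particles.

\subsection{The space of marked clusters}
For $1\le i\le j\le N$ let $I=[i,j]$ and $m=j-i+1$. Let $\Omega_I$ be the face of $\overline{\Omega}_N$ on which $x_i=\dots=x_j$, and call this common value $x$. We give $\Omega_I$ Lebesgue measure in the coordinates $(x_1,\dots,x_{i-1},x,x_{j+1},\dots,x_N)$. Put
\[
\cK_N=\bigoplus_IL^2(\Omega_I),\qquad \|h\|^2=\sum_Ic^{m-1}\|h_I\|^2 .
\]
The summands with $m=1$ form a subspace $\cK^1_N=\cH_N^{\oplus N}$, and we write $h_i=h_{[i,i]}$. Let $\iota\psi=(\psi,\dots,\psi)\in\cK_N^1$, and let $\sX$ multiply $h_I$ by $x/N$.

\begin{defin}\label{DEFLAX}
Let $\mathcal D$ consist of the families of Schwartz functions $h_I$ on the closed faces such that, for all $i<j$,
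\begin{equation}\label{JUMP}
h_{[i,j-1]}-h_{[i+1,j]}=(m-1)c\,h_{[i,j]}\quad\text{on }\Omega_{[i,j]} .
\end{equation}
The \emph{quantum Lax operator} $\cL$ is the closure of the operator on $\mathcal D$ given by
\begin{equation}\label{LAX}
(\ii\cL h)_{[i,j]}=\frac1m\,\partial_xh_{[i,j]}-\frac12\big(h_{[i,j-1]}+h_{[i+1,j]}\big)\Big|_{\Omega_{[i,j]}},
\end{equation}
where the last term is omitted if $i=j$.
\end{defin}

\begin{propo}\label{SA}
$\cL$ is self-adjoint.
\end{propo}

\begin{proof}
The domain $\mathcal D$ is dense. Indeed, a smooth function compactly supported in the interior of one face can be completed to an element of $\mathcal D$ by components of arbitrarily small norm. To do so, work downward in $m$: the relations \eqref{JUMP} prescribe only boundary values, and these can be extended into thin boundary layers. For a function on $\Omega_{[i,j]}$, use the components $[i,j']$ with $j'<j$ first, and then the others inside $[i,j]$ as in \eqref{BC} below, all multiplied by a common cutoff in $x_j-x_i$ that equals $1$ near $0$.

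For $h\in\mathcal D$ we compute $2\operatorname{Re}\langle h,\ii\cL h\rangle$. The derivative in \eqref{LAX} gives boundary terms where the cluster meets its right or left neighbor. A face $\Omega_{[i,j]}$ with $m\ge2$ receives two of them, from $[i,j-1]$ and from $[i+1,j]$. By \eqref{JUMP} their sum is
\[
\frac{c^{m-2}}{m-1}\int_{\Omega_{[i,j]}}\big(|h_{[i,j-1]}|^2-|h_{[i+1,j]}|^2\big)
=c^{m-1}\operatorname{Re}\int_{\Omega_{[i,j]}}\overline{h_{[i,j]}}\,\big(h_{[i,j-1]}+h_{[i+1,j]}\big).
\]
This cancels the contribution of the last term in \eqref{LAX}. So $\cL$ is symmetric.

Let $\operatorname{Re}\kappa>0$, and let $\sigma$ be any family of Schwartz functions. The equation $(\kappa+\ii\cL)h=\sigma$ together with \eqref{JUMP} is equivalent to
\begin{align}
\Big(\kappa+\frac{(m-1)c}2+\frac1m\partial_x\Big)h_{[i,j]}&=\sigma_{[i,j]}+h_{[i,j-1]}\big|_{\Omega_{[i,j]}},\label{ODE}\\
h_{[i,j]}&=h_{[i-1,j-1]}-mc\,h_{[i-1,j]}\qquad\text{at }x=x_{i-1},\ i\ge2,\label{BC}
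\end{align}
where $h_{[i,i-1]}=0$. This system is triangular for the lexicographic order on $(i,j)$. We solve it by integrating \eqref{ODE} from $x_{i-1}$, or from $-\infty$ if $i=1$. Each integration has a kernel $e^{-\lambda(x-x')}$ with $x'\le x$ and $\operatorname{Re}\lambda>0$, so it preserves the Schwartz class. Thus $\kappa+\ii\cL$ has dense range on $\mathcal D$.

The reflection $x_l\mapsto-x_{N+1-l}$, combined with multiplication of $h_I$ by $(-1)^m$, preserves $\mathcal D$ and changes the sign of $\cL$. So the range is also dense for $\operatorname{Re}\kappa<0$.
\end{proof}

\subsection{Charges from the quantum Lax operator}
For $z\notin\R$, the \emph{Baker--Akhiezer function} $\Psi(z)\colon\cH_N\to\cK_N^1$ is the projection of $(z-\cL)^{-1}\iota$ to $\cK^1_N$. Its components are operators $\Psi_i(z)$ on $\cH_N$, and $\|\Psi(z)\|\le\sqrt N/|\operatorname{Im}z|$.

\begin{propo}\label{CHARGES}
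For a wave packet $\psi_g$ and bounded continuous $f$, we have $(f(\cL)\iota\psi_g)_i=\psi_{f(k_i)g}$. Hence \eqref{COMPRESS} holds.
\end{propo}

\begin{proof}
If $G\in C_c^\infty$ is antisymmetric in $k_l,k_{l+1}$, then
\begin{equation}\label{ROBIN}
(\partial_{l+1}-\partial_l)\psi_G=c\,\psi_G\qquad\text{on }x_l=x_{l+1}.
\end{equation}
Indeed, with $d=k_{l+1}-k_l$, the factor $(\ii d-c)e^{\ii\theta(d)/2}=-|c+\ii d|$ is even in $d$. The rest of $e^{\ii S}$ is symmetric in $k_l,k_{l+1}$ on this hyperplane.

Let $\operatorname{Re}\kappa\ne0$. Put $G_I=g\prod_{l\in I}(\kappa+\ii k_l)^{-1}$, and let $h_I$ be the restriction of $\psi_{G_I}$ to $\Omega_I$. For $I=[i,j]$ with $i<j$, we have on $\Omega_I$
\[
h_{[i,j-1]}=(\kappa+\partial_j)\psi_{G_I},\qquad h_{[i+1,j]}=(\kappa+\partial_i)\psi_{G_I}.
\]
By \eqref{ROBIN}, the derivatives $\partial_l\psi_{G_I}$ for $l\in I$ form there an arithmetic progression with step $c\,h_I$. Its mean is $m^{-1}\partial_xh_I$. So the difference of the last two identities is \eqref{JUMP}, and their average says that $((\kappa+\ii\cL)h)_I=0$. For $i=j$ we have $(\kappa+\partial_i)h_i=\psi_g$.

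Hence $h=(\kappa+\ii\cL)^{-1}\iota\psi_g$, which proves the claim for $f(k)=(\kappa+\ii k)^{-1}$. These functions span a dense subspace of $C_0(\R)$, and bounded convergence gives the general case.
\end{proof}

\subsection{Commutation with positions}
Let $C_b^\infty$ be the space of smooth functions that are bounded together with all derivatives. For real $u\in C_b^\infty$ choose a primitive $U$, and put $\cU=N\sum_jU(x_j/N)$. This function acts by multiplication on $\cH_N$ and on $\cK_N$, compatibly with $\iota$ and $\sX$. For an operator $O$ between these spaces we write
\[
O^u=e^{-\ii\cU}Oe^{\ii\cU}.
\]

\begin{lema}\label{COV}
For $\zeta,u\in C_b^\infty$ with $u$ real,
\[
\cL^u=\cL+u(\sX),\qquad \|[\cL,\zeta(\sX)]\|\le\|\zeta'\|_\infty/N .
\]
\end{lema}

\begin{proof}
Both $e^{\ii\cU}$ and $\zeta(\sX)$ preserve $\mathcal D$. They commute with the last term of \eqref{LAX}, because on $\Omega_{[i,j]}$ the three clusters involved have the same position. Finally $m^{-1}\partial_x\cU=u(x/N)$ on $\Omega_I$, and $m^{-1}\partial_x[\zeta(x/N)]=\zeta'(x/N)/(mN)$.
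\end{proof}

\subsection{Causality}
The resolvent in the upper half-plane looks only to the left. A superscript $(n)$ indicates the operator for $n$ particles.

\begin{lema}\label{CAUSAL}
Let $\operatorname{Im}z>0$.
\begin{itemize}
\item[\rm(i)] For $\psi\in C_c^\infty(\Omega_N)$, the value $(\Psi_j(z)\psi)(x)$ depends only on $\psi$ at points $x'$ with $x'_l\le x_l$ for $l\le j$ and $x'_l=x_l$ for $l>j$.
\item[\rm(ii)] Let $j\le n<N$, fix $x_{n+1},\dots,x_N$, and let $P$ be the indicator of $\{x_n<x_{n+1}\}\subset\Omega_n$. In the variables $x_1,\dots,x_n$, the operator $\Psi_j(z)$ acts as $P\Psi_j^{(n)}(z)P=P\Psi^{(n)}_j(z)$.
\end{itemize}
For $\operatorname{Im}z<0$ the mirror images of these statements hold.
\end{lema}

\begin{proof}
Apply \eqref{ODE} and \eqref{BC} with $\kappa=-\ii z$. The formula for $h_{[i,j]}$ involves only clusters whose last index is at most $j$, and each integration moves a cluster to the left. The formula does not depend on $N$, and the variables $x_l$ with $l>j$ enter only as parameters. This gives (i), and it gives (ii) on $C_c^\infty$. All operators in (ii) are bounded, so (ii) extends by density.
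\end{proof}

\section{Quantum rapidity density: classical limit and symbols}\label{SECsymbols}

In this section we finish Part~I. We write $O\simeq O'$ if two bounded sequences of operators satisfy $\|O_N-O'_N\|\to0$.

\subsection{Asymptotic commutativity}
Let $\mathfrak B$ be the $C^*$-algebra of bounded sequences of operators on $\cH_N\oplus\cK_N$, modulo $\simeq$. By Lemma~\ref{COV} and uniform approximation, $\zeta(\sX)$ and $f(\cL)$ commute in $\mathfrak B$ when $\zeta$ is bounded and uniformly continuous and $f\in C_0(\R)$. So $\zeta\otimes f\mapsto\zeta(\sX)f(\cL)$ extends to a $*$-homomorphism $\pi$ on the closed span of these products.

The map $\hr(F)=N^{-1}\iota^*\pi(F)\iota$ is then a positive contraction into $\mathfrak B$ which extends \eqref{RHOHAT}. We use the same notation for any representing sequence. For real $u\in C_b^\infty$ and $f\in C_0(\R)$,
\begin{equation}\label{SHEAR}
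f(\cL)^u=f(\cL+u(\sX))\simeq\pi\big(f(k+u(X))\big).
\end{equation}
For resolvents far from the real axis this follows from the Neumann series. Both sides are $*$-homomorphisms in $f$, so it holds in general.

\begin{propo}\label{COMMUTE}
The elements $\hr(F)\in\mathfrak B$ with $F\in C_0(\R^2)$ commute.
\end{propo}

\begin{proof}
Represent $\mathfrak B$ faithfully on a Hilbert space, and restrict $\pi$ to $C_0((\R\cup\{\infty\})\times\R)$. By the spectral theorem, $\pi$ and $\hr$ extend to bounded Borel functions. The extensions turn bounded pointwise convergence into strong convergence.

Let $f_1,f_2\in C_0(\R)$, and let $u$ be smooth and constant outside a compact set. By \eqref{COMPRESS} and \eqref{SHEAR}, $\hr(f_l(k+u(X)))$ is the class of $N^{-1}Q_{f_l}^u$. Charges commute, so
\begin{equation}\label{SAMEU}
\big[\hr(f_1(k+u(X))),\,\hr(f_2(k+u(X)))\big]=0 .
\end{equation}
By pointwise approximation, \eqref{SAMEU} also holds for step functions $u$ that are constant outside a compact set.

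Let $J_1,J_2$ be disjoint bounded intervals. Take $u=0$ on $J_1$, $u=M$ on $J_2$ and $u=2M$ elsewhere, and replace $f_2$ by $f_2(\cdot-M)$. Letting $M\to\infty$ shows that $\hr(1_{J_1}\otimes f_1)$ and $\hr(1_{J_2}\otimes f_2)$ commute. For $J_1=J_2$, take $u=0$ on $J_1$ and $u=M$ elsewhere, and leave $f_2$ unchanged. Linear combinations and uniform limits finish the proof.
\end{proof}

This completes Part~I. The elements $\hr(F)$, $F\in C_0(\R^2)$, and the identity of $\cH_N$ generate a separable commutative $C^*$-algebra. Each of its characters has the form $\hr(F)\mapsto\rho(F)$ for a positive measure $\rho$ of mass at most one. Therefore every sequence of unit vectors has a subsequence satisfying \eqref{LAW}, with $\PP$ a probability law on such measures. We exclude loss of mass in Section~\ref{SECproof}.

\subsection{Symbols}
Call a bounded sequence of vectors \emph{regular} if it has a limit law carried by $\cP_c$. A \emph{polynomial} $p(\rho)$ is a polynomial in finitely many $\rho(F)$ with $F\in C_0(\R^2)$. It defines $p(\hr)$ up to $\simeq$. Polynomials are dense in $L^2(\PP)$ by the Stone--Weierstrass theorem. If $\psi_N$ has limit law $\PP$, then $p(\hr)\psi_N$ has limit law $|p|^2\PP$.

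\begin{defin}\label{DEFSYMBOL}
A bounded sequence of operators $O_N$ on $\cH_N$ has \emph{symbol} $o$, a bounded Borel function on $\cP_c$, if the following holds. For every regular sequence $\psi_N$ with law $\PP$, and every $\epsilon>0$, there is a polynomial $p$ with
\[
\|o-p\|_{L^2(\PP)}<\epsilon,\qquad \limsup_N\|(O_N-p(\hr))\psi_N\|<\epsilon .
\]
\end{defin}

In this case $\langle\psi_N,O_N\psi_N\rangle\to\int o\,d\PP$ and $\|O_N\psi_N\|\to\|o\|_{L^2(\PP)}$. By the triangle inequality, one may replace the pair $(p(\hr),p)$ in the definition by any sequence and its symbol. In particular, symbols pass to limits that are uniform in $N$ and $\rho$.

Let $\rho^u$ be the image of $\rho$ under $(X,k)\mapsto(X,k+u(X))$.

\begin{lema}\label{RULES}
Let $O,O'$ have symbols $o,o'$.
\begin{itemize}
\item[\rm(i)] $O+O'$, $OO'$ and $e^{O}$ have symbols $o+o'$, $oo'$ and $e^o$.
\item[\rm(ii)] For bounded continuous $\zeta,f$, the operator $\hr(\zeta\otimes f)$ has symbol $\rho(\zeta\otimes f)$, and its adjoint has the conjugate symbol.
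\item[\rm(iii)] $O^u$ has symbol $\rho\mapsto o(\rho^u)$.
\end{itemize}
Statement {\rm(ii)} remains true with $\cP$ in place of $\cP_c$.
\end{lema}

\begin{proof}
(i) For the product, first choose $p'$ for $O'$ and $\psi_N$. Then choose $p$ for $O$ and the regular sequence $p'(\hr)\psi_N$. The polynomial $pp'$ has the required properties, up to a constant factor in $\epsilon$. Sums are clear, and the exponential series converges uniformly.

(ii) Let $\chi\in C_c(\R)$ with $0\le\chi\le1$, and put $E=\chi(\sX)\chi(\cL)$. Since $\rho$ has mass one,
\[
N^{-1}\|(1-E)\iota\psi_N\|^2\to\int\rho\big((1-\chi\otimes\chi)^2\big)\,d\PP ,
\]
and the limit tends to zero as $\chi\uparrow1$. Moreover $\zeta(\sX)f(\cL)E\simeq f(\cL)\zeta(\sX)E\simeq\pi(\zeta\chi\otimes f\chi)$. So we may take $p(\rho)=\rho(\zeta\chi\otimes f\chi)$, and its conjugate for the adjoint.

(iii) By \eqref{SHEAR}, $\hr(F)^u\simeq\hr(F(X,k+u(X)))$ for $F\in C_0(\R^2)$. So $e^{\ii\cU}\psi_N$ is regular, and its law is the image of $\PP$ under $\rho\mapsto\rho^u$. Apply Definition~\ref{DEFSYMBOL} to this sequence.
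\end{proof}

\section{Quantum free coordinates: exact formula and classical limit}\label{SECfree}

In this section we show that the variables conjugate to the rapidities converge to the free coordinates of Section~\ref{SECclassical}. We also compute their commutator with the trap.

In the representation of Theorem~\ref{PLANCH} put $y_j=\ii\partial_{k_j}$, so that $e^{\ii\alpha y_j}$ translates $k_j$ by $\alpha$. Let $\mathcal F$ be the space of entire functions that decay faster than any power, uniformly in each horizontal strip. For $a\in\R$ and $f\in\mathcal F$ define
\[
A_{a,f}=\frac1N\sum_{j=1}^Ne^{\ii\alpha y_j}f(k_j),\qquad \alpha=\frac aN,\qquad \xi_{a,f}(y,k)=e^{\ii ay}f(k).
\]
These operators have norm at most $\sup_\R|f|$. Direct computation gives
\begin{equation}\label{FREE}
A_{a,f}^*\simeq A_{-a,\bar f},\qquad \ii N[H,A_{a,f}]=A_{a,\,\ii a(2k+\alpha)f}\simeq A_{a,\,2\ii akf},
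\end{equation}
where $\bar f(z)=\overline{f(\bar z)}$. Constants in this section may depend on $a$, $f$, $c$ and $V$, but not on $N$.

\subsection{Partial charges}
Write $Q(w)=\sum_j\Psi_j(w)$ for the charge of $(w-k)^{-1}$. On $\cK_N^1$ define the charges to the left and to the right of the marked particle by
\[
(Q^<(w)h)_i=\sum_{j<i}\Psi_j(w)h_i\quad(\operatorname{Im}w>0),\qquad
(Q^>(w)h)_i=\sum_{j>i}\Psi_j(w)h_i\quad(\operatorname{Im}w<0).
\]

\begin{lema}\label{PARTIAL}
\begin{itemize}
\item[\rm(i)] $Q^<(w)$ commutes with bounded functions of $\sX$.
\item[\rm(ii)] For $\tau\in\R$, real $u\in C_b^\infty$ and $r\ge0$, we have $\|\partial_\tau^r\,Q^<(w)^{\tau u}\|\le r!\,N\|u\|_\infty^r/|\operatorname{Im}w|^{r+1}$.
\item[\rm(iii)] If $h_i=\psi_G$ with $G\in C_c^\infty$ antisymmetric in $k_1,\dots,k_{i-1}$, then $Q^<(w)$ multiplies $G$ by $\sum_{j<i}(w-k_j)^{-1}$.
\end{itemize}
The mirror statements hold for $Q^>$. The bound {\rm(ii)} also holds for $Q(w)$ and for $\sqrt N\,\Psi(w)$.
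\end{lema}

\begin{proof}
Fix $i$ and $x_i,\dots,x_N$. By Lemma~\ref{CAUSAL}(ii), $Q^<(w)$ acts on the $i$th component as
\begin{equation}\label{FIBER}
PQ^{(i-1)}(w)P=PQ^{(i-1)}(w),\qquad Q^{(i-1)}(w)=\iota^*(w-\cL^{(i-1)})^{-1}\iota .
\end{equation}
This proves (i). Conjugation commutes with $P$. By the computation in Lemma~\ref{COV}, it adds $\tau u(x/N)$ to $\cL^{(i-1)}$. Differentiating the resolvent gives (ii), and likewise for $Q$ and $\Psi$.

In (iii), the terms of $S$ that couple $k_1,\dots,k_{i-1}$ to the other rapidities are symmetric in $k_1,\dots,k_{i-1}$. So $\psi_G$ is an $(i-1)$-particle wave packet in $x_1,\dots,x_{i-1}$, and \eqref{FIBER} applies.
\end{proof}

\subsection{Free coordinates from the quantum Lax operator}
Let $\Gamma$ be the positively oriented boundary of the strip $|\operatorname{Im}z|<c/2$. For $z\in\Gamma$ put
\begin{gather*}
K(z)=\int_0^\alpha\big[Q^<(z+s+\ii c)+Q^>(z+s-\ii c)\big]ds,\\
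K^{\rm tot}(z)=\frac12\int_0^\alpha\big[Q(z+s+\ii c)+Q(z+s-\ii c)\big]ds .
\end{gather*}
Both operators have norm at most $4|a|/c$.

\begin{propo}\label{EXACT}
For every $N$,
\begin{equation}\label{EXACTEQ}
A_{a,f}=\Big(1+\frac{\alpha^2}{c^2}\Big)^{-1/2}\int_\Gamma\frac{f(z)\,dz}{2\pi\ii}\ \frac1N\,\iota^*e^{\ii a\sX}e^{-K(z)}\Psi(z)\,e^{K^{\rm tot}(z)} .
\end{equation}
\end{propo}

\begin{proof}
On a wave packet, a change of variables gives
\[
A_{a,f}\psi_g(x)=\frac1N\sum_i(2\pi)^{-N/2}\int f(k_i)g(k)e^{\ii S(x,k+\alpha e_i)}dk,
\]
and
\[
S(x,k+\alpha e_i)-S(x,k)=\alpha x_i+\frac12\sum_{j\ne i}\sgn(i-j)\int_0^\alpha\varphi(k_i+s-k_j)\,ds .
\]
Put $r_j^\pm=(z+s\pm\ii c-k_j)^{-1}$, so that $\varphi(z+s-k_j)=\ii(r_j^+-r_j^-)$. Then
\begin{equation}\label{SPLIT}
\frac\ii2\sum_{j\ne i}\sgn(i-j)\varphi(z+s-k_j)=\frac12\sum_{j\ne i}(r_j^++r_j^-)-\sum_{j<i}r_j^+-\sum_{j>i}r_j^- .
\end{equation}
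By Proposition~\ref{CHARGES} and Lemma~\ref{PARTIAL}(iii), the $i$th component of $e^{-K(z)}\Psi(z)e^{K^{\rm tot}(z)}\psi_g$ is $\psi_G$, where
\[
G=\frac g{z-k_i}\exp\int_0^\alpha\Big[\frac12\sum_{j}(r_j^++r_j^-)-\sum_{j<i}r_j^+-\sum_{j>i}r_j^-\Big]ds .
\]
Indeed, every term of the exponential series stays antisymmetric in $k_1,\dots,k_{i-1}$ and in $k_{i+1},\dots,k_N$.

The only pole of $G$ in the strip is $z=k_i$. There the term $j=i$ of the first sum contributes $\int_0^\alpha s(s^2+c^2)^{-1}ds=\frac12\log(1+\alpha^2/c^2)$. The residue theorem and \eqref{SPLIT} give \eqref{EXACTEQ} on wave packets. Both sides are bounded operators.
\end{proof}

\subsection{Classical limit}

\begin{propo}\label{SYMBOLA}
$A_{a,f}$ has symbol $\rho\mapsto(\Phi\rho)(\xi_{a,f})$.
\end{propo}

\begin{proof}
By \eqref{FREE} it suffices to show that $A_{a,f}^*$ has the conjugate symbol. Fix $z\in\Gamma$ and a regular sequence $\psi_N$ with law $\PP$. We first find the symbol of $B^*$, where
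\[
B=N^{-1}\iota^*e^{\ii a\sX}e^{-K(z)}\Psi(z).
\]
To do so we freeze the position of the marked particle in $K=K(z)$.

For $\delta>0$ and $q\in\mathbb Z$ choose smooth functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi_q$ is supported in $|X-q\delta|<\delta$, and $\sum_q\chi_q=1$;
\item $\zeta_q^<$ equals $1$ for $X\le(q-2)\delta$ and $0$ for $X\ge(q-1)\delta$, and $\zeta_q^>$ is its mirror image about $q\delta$;
\item $\eta_q$ equals $1$ on $|X-q\delta|\le2\delta$ and is supported in $|X-q\delta|<3\delta$.
\end{itemize}
Let $n_q=\sum_j\eta_q(x_j/N)$. Define $K_q$ on $\cH_N$ in the same way as $K$, with $Q^\lessgtr(w)$ replaced by $Q_q^\lessgtr(w)=\sum_j\zeta_q^\lessgtr(x_j/N)\Psi_j(w)$. Then $\|K_q\|\le4|a|/c$, and
\[
K_q\simeq a\,\hr\big(\zeta_q^<\otimes(z+\ii c-k)^{-1}\big)+a\,\hr\big(\zeta_q^>\otimes(z-\ii c-k)^{-1}\big).
\]
So $K_q^*$ has a symbol, by Lemma~\ref{RULES}(ii).

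Let $K_q$ act on $\cK_N^1$ componentwise. It commutes with $\chi_q(\sX)$. Indeed, on the $i$th component, the terms $j<i$ of $Q_q^<$ do not move $x_i$. By Lemma~\ref{CAUSAL}(i), the terms $j\ge i$ vanish when multiplied by $\chi_q(x_i/N)$ on either side. The same holds for $Q_q^>$ by reflection.

On the $i$th component, with $x_i/N\in\operatorname{supp}\chi_q$ and $x_i,\dots,x_N$ fixed, Lemma~\ref{CAUSAL}(ii) gives
\[
\big(Q^<(w)-Q_q^<(w)\big)^*=P\iota^*(\bar w-\cL^{(i-1)})^{-1}\big(1-\zeta_q^<(x/N)\big)\iota P .
\]
There $\sum_{j<i}(1-\zeta^<_q(x_j/N))^2\le n_q$. Also $\sum_i\chi_q(x_i/N)^2\le n_q$. Together with the mirror estimate, this gives for all $\psi\in\cH_N$
\[
\|(K-K_q)^*\chi_q(\sX)\iota\psi\|\le C|\alpha|\sqrt N\,\|n_q\psi\|\le C\sqrt N\,\|\hr(\eta_q\otimes1)\psi\| .
\]
By Duhamel's formula,
\[
E_q:=e^{-K^*}\chi_q(\sX)\iota\psi_N-\chi_q(\sX)\iota\,e^{-K_q^*}\psi_N
=-\int_0^1e^{-(1-t)K^*}(K-K_q)^*\chi_q(\sX)\iota\,e^{-tK_q^*}\psi_N\,dt .
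\]
Lemma~\ref{RULES} and dominated convergence in $t$ now give
\[
\limsup_NN^{-1}\|E_q\|^2\le C\int\rho(\eta_q\otimes1)^2\,d\PP .
\]
By Lemma~\ref{PARTIAL}(i), $E_q$ is supported where $\sX\in\operatorname{supp}\chi_q$. These sets overlap at most twice, so $\|\sum_qE_q\|^2\le2\sum_q\|E_q\|^2$.

Put $\chi=\sum_{|q|\le\delta^{-2}}\chi_q$ and
\[
B_\delta^*=\sum_{|q|\le\delta^{-2}}\hr\big(\chi_qe^{\ii aX}\otimes(z-k)^{-1}\big)^*e^{-K_q^*}.
\]
Since $e^{\ii a\sX}$ commutes with $K$ and $\|\Psi(z)\|\le C\sqrt N$, we obtain
\[
\limsup_N\|(B^*-B_\delta^*)\psi_N\|^2\le C\int\Big[\sum_q\rho(\eta_q\otimes1)^2+\rho\big((1-\chi)\otimes1\big)\Big]d\PP .
\]
The right side tends to zero with $\delta$, because $\PP$ is carried by $\cP_c$. Each $B_\delta^*$ has a symbol, by Lemma~\ref{RULES}. As $\delta\to0$ these symbols converge boundedly and pointwise on $\cP_c$ to the conjugate of
\[
\int\frac{e^{\ii aX}}{z-k}\exp\Big(-a\int_{X'<X}\frac{d\rho(X',k')}{z+\ii c-k'}-a\int_{X'>X}\frac{d\rho(X',k')}{z-\ii c-k'}\Big)d\rho(X,k).
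\]
This conjugate is therefore the symbol of $B^*$.

By Lemma~\ref{RULES}, the adjoint of $e^{K^{\rm tot}(z)}$ has as symbol the conjugate of
\[
\exp\frac a2\int\Big(\frac1{z+\ii c-k'}+\frac1{z-\ii c-k'}\Big)d\rho(X',k').
\]
The operator under the integral in \eqref{EXACTEQ} is bounded and Lipschitz in $z$, uniformly in $N$. So symbols may be integrated over $\Gamma$, by Riemann sums. Take the residue at $z=k$ and recombine the exponents as in \eqref{SPLIT}. The result is the conjugate of $\int e^{\ii aY_\rho(X,k)}f(k)\,d\rho$.
\end{proof}

\subsection{The force}

\begin{propo}\label{FORCE}
The commutators $\ii N[H_V,A_{a,f}]$ are bounded uniformly in $N$ and have symbol
\[
\rho\mapsto(\Phi\rho)(b_\rho\cdot\nabla\xi_{a,f}).
\]
\end{propo}

\begin{proof}
Write $A=A_{a,f}$ and $\xi=\xi_{a,f}$, and put
\[
A(\tau)=e^{\ii\tau NW}Ae^{-\ii\tau NW}=A^{-\tau V'}.
\]
Conjugate \eqref{EXACTEQ} factor by factor and apply Lemma~\ref{PARTIAL}(ii). This shows that $A(\tau)$ is twice differentiable in norm, with derivatives bounded uniformly in $\tau$ and $N$. Hence
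\[
\big\|\ii N[W,A]-\tau^{-1}(A(\tau)-A)\big\|\le C|\tau| .
\]
By Lemma~\ref{RULES}(iii) and Proposition~\ref{SYMBOLA}, $A(\tau)$ has symbol
\[
\int\xi\Big(X+\frac12\int\sgn(X-X')\,\varphi\big(k-k'-\tau V'(X)+\tau V'(X')\big)d\rho(X',k'),\ k-\tau V'(X)\Big)d\rho(X,k).
\]
The second $\tau$-derivative of this expression is bounded uniformly in $\rho$. Letting $\tau\to0$, we see that $\ii N[W,A]$ has symbol
\[
\int\big[\beta_\rho\,(\partial_y\xi)(Y_\rho,k)-V'(X)\,(\partial_k\xi)(Y_\rho,k)\big]d\rho .
\]
By \eqref{FREE} and Proposition~\ref{SYMBOLA}, $\ii N[H,A]$ has symbol $(\Phi\rho)(2k\,\partial_y\xi)$.

Finally, $A$ and $A^*$ preserve the domains of $H$ and of $W$, because their conjugates under these two groups are differentiable in norm. By interpolation they preserve both form domains. So the commutator with the form sum $H_V$ is the sum of the two bounded commutators.
\end{proof}

\section{Trapped gas: hydrodynamic limit}\label{SECproof}

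In this section we prove Part~II of Theorem~\ref{MAIN} in five steps. Steps 1 and 2 show that limit laws exist and are carried by $\cP_c$. Step 3 shows that they are carried by $\cA$. Steps 4 and 5 determine their evolution.

\subsection{Step 1: No loss of mass}
Since $V\ge0$, conservation of $H_V$ gives $\langle H\rangle\le CN$ in the state $\psi_N(T)$, for all $T$. Let $\chi\in C_c^\infty(\R)$ take values in $[0,1]$ and equal $1$ on $[-1,1]$, and put $\chi_M=\chi(\cdot/M)$. The continuity equation for the particle density and the Cauchy--Schwarz inequality give
\[
\Big|\frac d{dT}\big\langle\hr(\chi_M\otimes1)\big\rangle\Big|\le\frac{2\|\chi'\|_\infty}M\Big(\frac{\langle H\rangle}N\Big)^{1/2}.
\]
So \eqref{HYP} holds for $\psi_N(T)$ at each $T$. By \eqref{COMPRESS},
\[
\|(1-\chi_M(\cL))\iota\psi_N(T)\|^2=\big\langle Q_{(1-\chi_M)^2}\big\rangle\le\langle H\rangle/M^2 .
\]
Therefore $\langle\hr(\chi_M\otimes\chi_M)\rangle\to1$ as $N\to\infty$ and then $M\to\infty$. So the subsequential laws $\PP$ of Section~\ref{SECsymbols} are carried by $\cP$. By Lemma~\ref{RULES}(ii) and monotone convergence, they satisfy
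\begin{equation}\label{ENERGY}
\int\rho(k^2)\,d\PP\le C .
\end{equation}

\subsection{Step 2: No atoms}
For $0<\ell\le1$ and $\phi\in H^1([0,\ell]^2)$,
\[
\int|\phi|^2\le2\ell\int_0^\ell|\phi(x,x)|^2dx+2\ell^2\int|\partial_2\phi|^2 .
\]
Cut the line into boxes of length $\ell$. On each product of boxes in $\R^N$, group the particles that share a box into as many disjoint pairs as possible, and apply this inequality to each pair. Since $c>0$, we obtain the form inequality
\[
D:=\sum_{\rm boxes}(n_{\rm box}-1)_+\le C\ell H,
\]
where $n_{\rm box}$ counts the particles in a box.

An interval of length $6\delta N$ contains at most $6\delta N/\ell+2+D$ particles. Take $\ell=\sqrt\delta$, and let $\eta_q$ be as in the proof of Proposition~\ref{SYMBOLA}. Since $\sum_q\eta_q\le6$, Lemma~\ref{RULES}(ii) gives
\[
\int\sum_q\rho(\eta_q\otimes1)^2\,d\PP\le C\sqrt\delta .
\]
The integrand is at least the square of the largest atom of the $X$-marginal. So $\PP$ is carried by $\cP_c$, and the results of Section~\ref{SECfree} apply.

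\subsection{Step 3: The Pauli principle}
Let $0\le\chi\in C_c^\infty(\R)$, and let $f\in\mathcal F$ be real on $\R$. The one-particle operator $f(k)\chi(y/N)f(k)$ is nonnegative with trace $\frac N{2\pi}\int\chi\int f^2$. On antisymmetric functions, therefore,
\[
\frac1N\sum_jf(k_j)\chi(y_j/N)f(k_j)\le\frac1{2\pi}\int\chi\int f^2 .
\]
Write $\chi(y)=\int\widehat\chi(a)e^{\ii ay}da$. The left side is $\int\widehat\chi(a)A_{a,f^2}\,da+O(1/N)$. Take its expectation in $p(\hr)\psi_N(T)$, and use Proposition~\ref{SYMBOLA} and dominated convergence in $a$. For every polynomial $p$ we get
\[
\int(\Phi\rho)(\chi\otimes f^2)\,|p|^2d\PP\le\frac1{2\pi}\int\chi\int f^2\int|p|^2d\PP .
\]
Polynomials are dense in $L^2(\PP)$, and a countable family of pairs $(\chi,f)$ suffices to bound a measure. So $\Phi\rho\le(2\pi)^{-1}dy\,dk$ almost surely. By Lemma~\ref{ADM}(ii), $\PP$ is carried by $\cA$.

\subsection{Step 4: The Liouville equation}
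Enumerate the functions $e^{\ii ay+\ii a'k-k^2}$ with $a,a'\in\mathbb Q$ as $\xi_1,\xi_2,\dots$, and let $A_1,A_2,\dots$ be the corresponding operators $A_{a,f}$. This family of functions is closed under complex conjugation and separates measures. Put
\[
\Lambda_l(\rho)=(\Phi\rho)(\xi_l),\qquad B_l(\rho)=(\Phi\rho)(b_\rho\cdot\nabla\xi_l).
\]
Each of these is a bounded Borel function. By Lemma~\ref{STAB}, $\Lambda=(\Lambda_l)$ is a continuous injection of the Polish space $\cA$ into $\mathbb C^\infty=\R^\infty$. So its image and its inverse are Borel.

By Proposition~\ref{FORCE}, the expectation of any product $A_{l_1}\cdots A_{l_n}$ in $\psi_N(T)$ is Lipschitz in $T$, uniformly in $N$. From any subsequence, extract a further one along which all these expectations converge for every $T$. Fix $T$. By Proposition~\ref{SYMBOLA}, all subsequential limit laws give the same moments to $\Lambda$, so they coincide. Hence $\psi_N(T)$ has a limit law $\PP_T$ along our subsequence, for every $T$. The image of $\PP_T$ under $\Lambda$ is weakly continuous in $T$.

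Integrate the Heisenberg equation for a product, and expand the commutator by the Leibniz rule. Pass to the limit using Propositions~\ref{SYMBOLA} and~\ref{FORCE}, Lemma~\ref{RULES}(i) and dominated convergence. For every polynomial $F$ in finitely many variables we obtain
\begin{equation}\label{LIOUVILLE}
\int F(\Lambda)\,d\PP_T=\int F(\Lambda)\,d\PP_0+\int_0^T\!\!\int\sum_l(\partial_lF)(\Lambda)\,B_l\,d\PP_s\,ds .
\end{equation}
The coordinates are bounded. So \eqref{LIOUVILLE} extends to $C^1$ functions of the real and imaginary parts of finitely many coordinates.

\subsection{Step 5: Superposition and uniqueness}
We use the following theorem.

\begin{theom}[Ambrosio--Trevisan {\cite[Theorem 7.1]{AT}}]\label{SUPER}
Let $(\mu_T)_{0\le T\le T_0}$ be a weakly continuous family of probability measures on $\R^\infty$. Let $B$ be a Borel vector field, each of whose components is integrable for $\mu_T\,dT$. Suppose that the continuity equation with field $B$ holds for smooth test functions of finitely many coordinates. Then there is a probability measure on continuous paths, with marginals $\mu_T$, concentrated on paths whose coordinates are absolutely continuous and satisfy $\dot\gamma=B(\gamma)$ almost everywhere.
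\end{theom}

Apply this to the images of $\PP_T$ under $\Lambda$, with the field $(B_l\circ\Lambda^{-1})$ extended by zero. By Step~3, \eqref{ENERGY} and Fubini's theorem, almost every path has the following form. There is a set $E\ni0$ of full measure on which $\gamma(T)=\Lambda(\rho_T)$ with $\rho_T\in\cA$, and $\rho_0(k^2)+\int_0^{T_0}\rho_T(k^2)\,dT<\infty$.

The equation for $\gamma$ is \eqref{VLASOV} for the test functions $\xi_l$. By continuity it holds for all real $a,a'$. It then holds for all $\xi\in C_c^\infty(\R^2)$, by writing $e^{k^2}\xi$ as a Fourier integral. So $\rho_T$ is a Vlasov solution with values in $\cA$.

By Proposition~\ref{EQUIV}, it extends to the unique weak solution of \eqref{GHD} on $[0,T_0]$ with initial value $\rho_0$. By continuity, $\gamma(T)=\Lambda(\rho_T)$ for all $T\in[0,T_0]$. Since $T_0$ is arbitrary, $\PP_0$-almost every $\rho_0$ has a unique global weak solution, and $\PP_T$ is the law of $\rho_T$. This law does not depend on the subsequence, so the whole sequence $\psi_N(T)$ has limit law $\PP_T$. Finally, \eqref{LLN} follows from Lemma~\ref{RULES}(ii). \qed

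\end{document}
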